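# The exact complexity of McKean–Vlasov equations and the optimality of multilevel Monte Carlo

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the dimension-uniform cost of solving McKean–Vlasov equations with Lipschitz interaction kernels. Root-mean-square accuracy $\varepsilon$ costs $\Theta(\varepsilon^{-2}\log^4(1/\varepsilon))$, both for expectations and for paths. The upper bound is attained by an explicit algorithm. It allows Lévy noise and monotone, superlinearly growing drift, diffusion and jump coefficients, all depending on the law. The best previous bound for Lipschitz kernels with law-dependent noise was $O(\varepsilon^{-4-\delta})$. The lower bound holds for all adaptive randomized algorithms. The same construction shows that the cost $\varepsilon^{-2}\log^2(1/\varepsilon)$ of Giles's multilevel Monte Carlo method is optimal, including the logarithm, for ordinary Lipschitz SDEs of unrestricted dimension.

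## 1. Setting and results

### 1.1 The equations

On $[0,1]$ consider the $\mathbb R^d$-valued equation
$$
dX_t=b(X_t,a_t)\,dt+\sigma(X_t,a_t)\,dW_t+\int_{\mathcal Z}\gamma(X_{t-},a_{t-},z)\,\tilde N(dt,dz),\qquad X_0=\xi, \tag{1}
$$
$$
a_t=\int k(X_t,y)\,\mu_t(dy),\qquad \mu_t=\operatorname{Law}(X_t).
$$
Here $W$ is a Wiener process and $\tilde N$ is a compensated Poisson measure with $\sigma$-finite intensity $\nu$. The objects $\xi,W,N$ are independent. The kernel $k$ takes values in a separable Hilbert space. Matrices carry the Hilbert–Schmidt norm $|\cdot|$.

Write $g=(\sigma,\gamma)$ and $\|g\|^2=|\sigma|^2+\int|\gamma|^2d\nu$. Let $\int g\,d\mathsf M$ denote the sum of the two stochastic integrals, so that $E|\int g\,d\mathsf M|^2=E\int\|g\|^2dt$.

Fix $\Lambda\ge1$, $r\ge0$ and $\kappa>1$. Let $\mathcal C$ be the class of all equations (1), **in all dimensions**, that satisfy the following conditions.

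**(A1)** $|k(x,y)-k(x',y')|\le\Lambda(|x-x'|+|y-y'|)$, and $|k(0,0)|+|b(0,0)|+\|g(0,0)\|+E|\xi|^2\le\Lambda$.

**(A2)** $|b(x,a)-b(x',a')|+\|g(x,a)-g(x',a')\|\le\Lambda\big((1+|x|+|x'|)^r|x-x'|+|a-a'|\big)$.

**(A3)** $2\langle x-x',b(x,a)-b(x',a)\rangle+\kappa\|g(x,a)-g(x',a)\|^2\le\Lambda|x-x'|^2$.

**(A4)** $\sup_t E\big[|X_t|^{6r+2}+\int|\gamma(X_t,a_t,z)|^{2r+2}\nu(dz)\big]\le\Lambda$.

Neelima, Biswas, Kumar, dos Reis and Reisinger [1, Theorem 2.1] prove that a McKean–Vlasov equation with square-integrable initial value, continuous drift, and coercive, monotone coefficients has a unique solution bounded in $L^2$. By Young's inequality, (A1)–(A3) imply their hypotheses.

In the Lipschitz case $r=0$, conditions (A3) and (A4) follow from (A1) and (A2) after enlarging $\Lambda$. For $r>0$, the moment bound on $X$ in (A4) follows from the higher-order coercivity and initial moment conditions of the same theorem.

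We distinguish three subclasses of $\mathcal C$.

- **(O)** Ordinary SDEs: $k=0$.
- **(S)** Interaction through expectations: $k(x,y)=k(y)$.
- **(D)** Interaction in the drift only: $b(x,a)=b(x,0)+a$ and $g(x,a)=g(x,0)$.

### 1.2 Tasks and cost

We consider two tasks.

- **(E)** Given a 1-Lipschitz $f$, compute $Ef(X_1)$ with root-mean-square error at most $\varepsilon$.
- **(P)** Given $(\xi,W,N)$, compute a step process $Y$ with $\sup_tE|Y_t-X_t|^2\le\varepsilon^2$.

In upper bounds we charge one unit for each evaluation of $b,\sigma,k$ or $f$, each random draw, and each vector or matrix operation. We also charge one unit for each jump increment $\int_t^{t+h}\!\int\gamma(x,a,z)\tilde N(ds,dz)$ with frozen $(x,a)$. This is the actual cost when $\gamma$ is linear in $z$ and the Lévy increments can be sampled. Corollary 3 does not use this convention.

In lower bounds we charge **only** for evaluations of $b,\sigma,k$. An algorithm may be any measurable, adaptive, randomized procedure. It may know the dimension and the initial law, and may evaluate the coefficients exactly at any points.

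### 1.3 Results

**Theorem 1 (upper bound).** There is $C=C(\Lambda,r,\kappa)$ with the following property. For every equation in $\mathcal C$ and every $\varepsilon\in(0,1/2]$, the explicit algorithm of Section 2 solves (E) and (P) at cost at most
$$C\varepsilon^{-2}\log^4(1/\varepsilon).$$
In the subclasses (O), (S) and (D), the cost is at most $C\varepsilon^{-2}\log^2(1/\varepsilon)$.

**Theorem 2 (lower bound).** There are $\Lambda_0(r,\kappa)$ and absolute constants $c,\varepsilon_0>0$ such that the following holds for $\Lambda\ge\Lambda_0$ and $\varepsilon\le\varepsilon_0$.

1. Every algorithm solving (E) or (P) on $\mathcal C$ has expected cost at least $c\,\varepsilon^{-2}\log^4(1/\varepsilon)$ on some equation.
2. Every algorithm solving (E) on (O), or either task on (S) or (D), has expected cost at least $c\,\varepsilon^{-2}\log^2(1/\varepsilon)$ on some equation.

The hard equations have no jumps, and their drift and diffusion are given by bounded Lipschitz kernels. Their dimension is polynomial in $1/\varepsilon$, and $f$ is a coordinate function.

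**Corollary 3 (jump kernels, point evaluations only).** Suppose the drift, diffusion and jump coefficients are
$$\int b_0(x,y)\mu(dy),\qquad \int\sigma_0(x,y)\mu(dy),\qquad \int\gamma_0(x,y,z)\mu(dy).$$
Assume that $k=(b_0,\sigma_0,\gamma_0)$ satisfies (A1), with $\gamma_0$ measured in $L^2(\nu)$, and that $\nu$ is finite and can be sampled. Then (E) and (P) can be solved from point values of $b_0,\sigma_0,\gamma_0$ at expected cost
$$C(\Lambda)\,(1+\nu(\mathcal Z))\,\varepsilon^{-2}\log^4(1/\varepsilon).$$

### 1.4 Previous results

The paper [1] proves propagation of chaos at a dimension-dependent rate, and time-discretization order arbitrarily close to $1/2$. Under Lipschitz assumptions alone, the best previous cost bounds were as follows, with $\delta>0$ arbitrary.

| Class | Previous bound | This paper |
|---|---|---|
| Kernels in drift and diffusion | $O(\varepsilon^{-4-\delta})$, Neufeld–Nguyen–Schmocker [2] | $\Theta(\varepsilon^{-2}\log^4\frac1\varepsilon)$ |
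| The same with finite-activity jumps | $O(\varepsilon^{-4-\delta})$, the same authors [3] | $\Theta(\varepsilon^{-2}\log^4\frac1\varepsilon)$ |
| Kernel in the drift only | $O(\varepsilon^{-2-\delta})$ for constant diffusion, Hutzenthaler–Kruse–Nguyen [4] | $\Theta(\varepsilon^{-2}\log^2\frac1\varepsilon)$ |
| Interaction through expectations | $O(\varepsilon^{-2-\delta})$, Bouillon–Samaey [5] | $\Theta(\varepsilon^{-2}\log^2\frac1\varepsilon)$ |
| Ordinary SDEs, task (E) | $O(\varepsilon^{-2}\log^2\frac1\varepsilon)$, Giles [6] | matching lower bound |

Reaching $\varepsilon^{-2-\delta}$ in the first row is posed as a problem in [2]. Corollary 3 solves it. The setting of [2, 3] allows the initial value and the coefficients at the origin to have size $S$ polynomial in $d$. Applying the corollary to $X/S$ with accuracy $\varepsilon/S$ covers that case.

For smooth kernels, Szpruch, Tan and Tse [7] obtained $O(\varepsilon^{-4}|\log\varepsilon|^3)$, and $O(\varepsilon^{-2}|\log\varepsilon|^2)$ in class (S). Other bounds near $\varepsilon^{-2}$ require linear dynamics [8], strong smoothness [9], or assumed multi-index convergence rates [10].

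Multilevel Monte Carlo was known to be optimal up to logarithmic factors in related models [11, 12]. I know of no earlier lower bound that matches its logarithm.

## 2. The upper bound

In this section $C$ denotes constants depending only on $\Lambda,r,\kappa$.

### 2.1 Time stepping

We use the projected Euler method of Beyn, Isaak and Kruse [13] and follow their stability argument. We need order exactly $1/2$ in the presence of superlinear jumps.

Let $h=2^{-\ell}$ and $t_n=nh$. Let $\Pi$ be the projection onto the ball of radius $h^{-1/(2r)}$, or the identity if $r=0$. Given an input process $A$, set $Y_0=\xi$ and
$$
Y_{t_{n+1}}=\Pi Y_{t_n}+h\,b(\Pi Y_{t_n},A_{t_n})+\int_{t_n}^{t_{n+1}}g(\Pi Y_{t_n},A_{t_n})\,d\mathsf M+h\zeta_n. \tag{2}
$$
Let $Y$ be constant on $[t_n,t_{n+1})$. The perturbations $\zeta_n$ are zero except in Section 2.5.

**Lemma 4.** For $0\le s\le t\le1$,
$$E\big[(1+|X_s|+|X_t|)^{2r}|X_t-X_s|^2\big]+E|a_t-a_s|^2\le C(t-s).$$

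*Proof.* Write $b_u,g_u,\gamma_u$ for the coefficients along the solution. The assumptions give $|a_u|\le C(1+|X_u|)$ and, for almost every $u$, $|b_u|+\|g_u\|\le C(1+|X_u|)^{r+1}$.

Put $D_u=X_u-X_s$ and $q=2r+2$. The first integrand in the lemma is at most $C(1+|X_s|)^{2r}|D_t|^2+C|D_t|^q$. The factor $(1+|X_s|)^r$ can be moved inside the integrals over $(s,t]$. Hence Itô's isometry and (A4) give
$$E\big[(1+|X_s|)^{2r}|D_t|^2\big]\le C\int_s^tE\big[(1+|X_s|)^{2r}(1+|X_u|)^{2r+2}\big]du\le C(t-s).$$

Next use the Taylor bound
$$|x+y|^q-|x|^q-q|x|^{q-2}\langle x,y\rangle\le C(|x|^{q-2}|y|^2+|y|^q).$$
Itô's formula, localization and Fatou's lemma yield
$$E|D_t|^q\le C\int_s^tE\Big[|D_u|^{q-1}|b_u|+|D_u|^{q-2}\|g_u\|^2+\int|\gamma_u|^qd\nu\Big]du.$$
Since $|D_u|\le|X_u|+|X_s|$, the expectation on the right is bounded by (A4).

Finally, (A1) gives $E|a_t-a_s|^2\le CE|X_t-X_s|^2$. ∎

**Lemma 5.** Let $W$ and $N$ be Wiener and Poisson with respect to a filtration $(\mathcal F_t)$ to which $X$ and $A$ are adapted. Assume that $A_{t_n}$ and $\zeta_n$ are square integrable, that $\zeta_n$ is $\mathcal F_{t_{n+1}}$-measurable, and that $E[\zeta_n\mid\mathcal F_{t_n},W,N]=0$. Then, for all $t\in[0,1]$,
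$$E|Y_t-X_t|^2\le Ch+Ch\sum_{n:\,t_{n+1}\le t}\Big(E|A_{t_n}-a_{t_n}|^2+hE|\zeta_n|^2\Big).$$

*Proof.* By induction, $Y$ is square integrable. Write $x,y,a,A$ for the values of $X,Y,a,A$ at $t_n$. Put $\alpha=E|A-a|^2$ and
$$\delta b=b(\Pi x,a)-b(\Pi y,a),\qquad\delta g=g(\Pi x,a)-g(\Pi y,a).$$
Then
$$X_{t_{n+1}}-Y_{t_{n+1}}=\Pi x-\Pi y+h\,\delta b+\int_{t_n}^{t_{n+1}}(\delta g+v_s)\,d\mathsf M+u-h\zeta_n,$$
where
$$u=x-\Pi x+\int_{t_n}^{t_{n+1}}\big(b_s-b(\Pi x,a)\big)ds+h\big(b(\Pi y,a)-b(\Pi y,A)\big),$$
$$v_s=g_s-g(\Pi x,a)+g(\Pi y,a)-g(\Pi y,A).$$

For every $p>0$ we have $|x-\Pi x|\le|x|(h^{1/2}|x|^r)^p$. Taking $p=3$ and $p=1$ and using (A4) gives
$$E|x-\Pi x|^2\le Ch^3,\qquad E\big[(1+2|x|)^{2r}|x-\Pi x|^2\big]\le Ch.$$
Together with (A2) and Lemma 4, these bounds give
$$E|u|^2\le Ch^2(h+\alpha),\qquad E\int_{t_n}^{t_{n+1}}\|v_s\|^2ds\le Ch(h+\alpha).$$

The term $h\zeta_n$ is orthogonal to all the others. Apply $|w+u|^2\le(1+h)|w|^2+(1+h^{-1})|u|^2$, then Itô's isometry, then $\|\delta g+v\|^2\le\kappa\|\delta g\|^2+C\|v\|^2$. The result is
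$$E|X_{t_{n+1}}-Y_{t_{n+1}}|^2\le(1+h)E\big[|\Pi x-\Pi y+h\delta b|^2+\kappa h\|\delta g\|^2\big]+Ch(h+\alpha)+h^2E|\zeta_n|^2.$$

By (A2) and the choice of radius, $h^2|\delta b|^2\le Ch|\Pi x-\Pi y|^2$. By (A3), and because $\Pi$ is 1-Lipschitz, the bracket is at most $(1+Ch)|x-y|^2$. Iteration proves the claim at grid points. Lemma 4 extends it to all $t$. ∎

### 2.2 The algorithm

The algorithm combines three known devices: multilevel Picard telescoping [4], level-dependent parameter grids (Heinrich [14]), and a shared ensemble in which fine levels read coarse ones [5, 8].

A *seed* $\omega$ is a copy of $(\xi,W,N)$, and $X(\omega)$ is the solution it drives. Draw once a *pool* of independent seeds $\omega^{j,i}$, for $j\ge0$ and $i\ge1$. Put
$$M_{\ell,j}=\ell\,2^{\ell-j},\qquad0\le j<\ell.$$

For any seed $\omega$, define $Y^0(\omega),Y^1(\omega),\dots$ recursively. The process $Y^\ell(\omega)$ is the scheme (2) with step $2^{-\ell}$, driven by $\omega$, with input
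$$
A^\ell_t(\omega)=\sum_{j=0}^{\ell-1}\frac1{M_{\ell,j}}\sum_{i=1}^{M_{\ell,j}}\Delta^{j,i}_t(\omega), \tag{3}
$$
where
$$
\Delta_t^{j,i}(\omega)=k\big(Y^j_t(\omega),Y^j_t(\omega^{j,i})\big)-k\big(Y^{j-1}_t(\omega),Y^{j-1}_t(\omega^{j,i})\big).
$$
Terms containing $Y^{-1}$ are omitted, and $A^0=0$.

The map $\omega\mapsto Y^\ell(\omega)$ depends only on the pool seeds with $j<\ell$. In the $j$th term of (3), both arguments of $k$ are coarse paths. This makes the term cheap, and it also preserves the independence used below.

For (P), output $Y^L(\omega)$, where $\omega$ is the given seed. For (E), output
$$
Q_L=\sum_{j=0}^{L-1}\frac1{M_{L,j}}\sum_{i=1}^{M_{L,j}}\Big(f\big(Y_1^j(\omega^{j,i})\big)-f\big(Y_1^{j-1}(\omega^{j,i})\big)\Big).
$$

### 2.3 Error

Let $\omega$ be independent of the pool. Set $e_\ell(t)=E|Y^\ell_t(\omega)-X_t(\omega)|^2$ and $e_{-1}=1$.

**Proposition 6.** We have $\sup_te_\ell(t)\le C2^{-\ell}$ and, for $L\ge1$, $E|Q_L-Ef(X_1)|^2\le C2^{-L}$.

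*Proof.* Let $\mathcal G_j$ be generated by the pool seeds of levels below $j$. The maps $Y^j(\cdot)$ and $Y^{j-1}(\cdot)$ are determined by $\mathcal G_j$, and $\omega^{j,i}$ is independent of $\mathcal G_j$. Their mean-square errors at $\omega^{j,i}$ are therefore also $e_j$ and $e_{j-1}$. By (A1),
$$E|\Delta_t^{j,i}|^2\le C\big(e_j(t)+e_{j-1}(t)\big). \tag{4}$$

Define
$$K_t^j=\int k\big(Y_t^j(\omega),Y_t^j(\omega')\big)P(d\omega'),\qquad K^{-1}=0.$$
Given $\omega$ and $\mathcal G_j$, the variables $\Delta_t^{j,i}$, $i\ge1$, are independent with mean $K_t^j-K_t^{j-1}$. They are measurable with respect to $\omega$ and $\mathcal G_{j+1}$. Thus the variables $\Delta_t^{j,i}-(K_t^j-K_t^{j-1})$ are orthogonal over all pairs $(j,i)$.

The conditional means in (3) telescope to $K_t^{\ell-1}$. Also $E|K_t^{\ell-1}-a_t|^2\le Ce_{\ell-1}(t)$ by (A1). Hence
$$
E|A_t^\ell-a_t|^2\le Ce_{\ell-1}(t)+C\sum_{j=0}^{\ell-1}\frac{e_j(t)+e_{j-1}(t)}{M_{\ell,j}}. \tag{5}
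$$

We prove by induction that $e_j(t)\le B2^{-j}e^{\lambda t}$ for suitable $B\ge1$ and $\lambda>0$. This holds for $j=-1$. Suppose it holds for all $j<\ell$. Since $\sum_{j=0}^{\ell-1}2^{-j}/M_{\ell,j}\le2^{-\ell}$, the right side of (5) is at most $CB2^{-\ell}e^{\lambda t}$.

Apply Lemma 5 with the whole pool included in $\mathcal F_0$. As $h\sum_{t_{n+1}\le t}e^{\lambda t_n}\le e^{\lambda t}/\lambda$, we obtain
$$e_\ell(t)\le C_12^{-\ell}+\frac{C_2}{\lambda}B2^{-\ell}e^{\lambda t},$$
with $C_1,C_2$ independent of $B,\lambda,\ell$. The choices $\lambda=2C_2$ and $B=\max(1,2C_1)$ close the induction.

For $Q_L$, repeat the derivation of (5) at $t=1$ with $f(y)-f(0)$ in place of $k(x,y)$. ∎

### 2.4 Cost

Choose $L=\lceil\log_2(C\varepsilon^{-2})\rceil$. In order of increasing $j<L$, compute and store $Y^0,\dots,Y^j$ at the seeds $\omega^{j,i}$ with $i\le M_{L,j}$. Since $M_{\ell,j}$ increases with $\ell$, these are all the pool paths ever needed.

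The $j$th term of (3) is constant on each interval of the grid of mesh $2^{-j}$. Computing it on all of $[0,1)$ therefore costs $C2^jM_{\ell,j}=C\ell2^\ell$. So $Y^0,\dots,Y^\ell$ at one seed cost at most $C(\ell+1)^22^\ell$, given the stored paths. The total cost is at most
$$CL^22^L+C\sum_{j<L}M_{L,j}(j+1)^22^j\le CL^42^L.$$

In classes (O) and (S), $A^\ell$ does not depend on the seed. All the inputs are computed once, at total cost $CL^22^L$. A seed of level $j$ then costs $C2^j$, and the total is $CL^22^L$.

### 2.5 Class (D) and Corollary 3

When the input enters linearly in the drift, it can be sampled, as in random batch and randomized multilevel methods [15, 16, 17].

Consider class (D). At each time step of each level $\ell\ge1$, draw $j\in\{0,\dots,\ell-1\}$ with probability $\pi_j$ proportional to $2^{-j/2}$, and draw $i$ uniformly from $\{1,\dots,M_{\ell,j}\}$. Use $\pi_j^{-1}\Delta^{j,i}_{t_n}$ in place of $A^\ell_{t_n}$.

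Regard these independent draws as part of the seed, revealed at the end of their time step. The resulting scheme is (2) with a conditionally centred $\zeta_n$. By (4),
$$E|\zeta_n|^2\le C\sum_{j=0}^{\ell-1}2^{j/2}\big(e_j(t_n)+e_{j-1}(t_n)\big). \tag{6}$$
Under the induction hypothesis this gives $hE|\zeta_n|^2\le CB2^{-\ell}e^{\lambda t_n}$, so the proof of Proposition 6 still applies. Each time step now costs $O(1)$, and the total cost is $CL^22^L$. This proves Theorem 1. ∎

For Corollary 3, let $b,\sigma,\gamma$ be the three coordinate projections of $a$. The third component of $A^\ell_t$ is a function of $z$, and it is needed in only two places.

First, it is needed at the atoms of $N$. A seed has $\nu(\mathcal Z)$ atoms on average, and each costs $C\sum_jM_{\ell,j}\le C\ell2^\ell$.

Second, it is needed in the compensator $\int A_t^\ell(z)\nu(dz)$, which enters linearly in the drift. Replace this integral by the average of $\lceil\nu(\mathcal Z)\rceil$ independent samples of $\nu(\mathcal Z)\pi_j^{-1}\Delta_t^{j,i}(z)$, with $z\sim\nu/\nu(\mathcal Z)$. Then (6) holds with a constant independent of $\nu(\mathcal Z)$.

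The error bound is unchanged, and the expected cost in Section 2.4 is multiplied by at most $C(1+\nu(\mathcal Z))$. ∎

## 3. The lower bound

The idea is as follows. Each particle carries a label $u$, and its state contains $H_uV$. Here $H_u$ is an unknown matrix, and $V$ is an iterated Itô integral whose $p$th singular value is of order $1/p$. Locating such a state to accuracy $\delta$ requires about $\delta^{-2}$ exact matrix–vector products. If $H_u$ can be seen only through an average over other particles, it requires about $\delta^{-2}\log^2(1/\delta)$ products.

We then hide independent signs in nested neighbourhoods of these states, at logarithmically many scales. This contributes another squared logarithm. Random signs go back to Bakhvalov [18]. Hiding information in high dimension follows the tradition of Nemirovski and Yudin [19].

We use two standard facts.

**(G1)** Let a $p\times q$ matrix, $q\le p$, have independent $N(0,1/p)$ entries. With probability at least $1-2e^{-px^2/2}$, all its singular values are within $\sqrt{q/p}+x$ of $1$ [20, Theorem II.13].

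**(G2)** If $Y$ is Gaussian with covariance $\mathsf C$ and $\phi$ is 1-Lipschitz, then $\operatorname{Var}\phi(Y)\le\|\mathsf C\|_{\rm op}$. This is the Gaussian Poincaré inequality.

### 3.1 The hard equations

Take $\tau=1$ for part 1 of Theorem 2 and $\tau=0$ for part 2. Let $n$ be a large integer, the query budget. Set
$$\eta=\frac1n,\quad m=n^3,\quad D=n^{10},\quad J=\Big\lfloor\frac{\log_2n}8\Big\rfloor,\quad\mathcal J=\{J+1,\dots,2J\}.$$
For $j\in\mathcal J$ put
$$\delta_j=2^{-j},\qquad T_j=\lfloor10^{-5}J^{2\tau}4^j\rfloor.$$
Let $R$ and $R_j$ be the powers of two satisfying
$$4n^2\le R<8n^2,\qquad\frac{8n}{JT_j}\le R_j<\frac{16n}{JT_j}.$$
For large $n$,
$$e^J\le T_j\le n/J,\qquad T_{j+1}\ge4T_j,\qquad18\eta\le\delta_j,\qquad R_j\text{ divides }R. \tag{7}$$

The unknown data are independent and consist of:

- $D\times m$ matrices $H_u$ and $G_{uv}$, for $1\le u,v\le R$, with independent $N(0,1/D)$ entries;
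- uniform random signs $s_{j,i}$, for $j\in\mathcal J$ and $0\le i<R_j$.

Put $\bar G_u=R^{-1}\sum_vG_{uv}$. By (G1) with $x=n^{-3}$ and a union bound, the event
$$\mathcal E=\big\{\|H_u^\top H_u-I\|_{\rm op}\le\eta^2,\ \|G_{uv}\|_{\rm op}\le2,\ \|\bar G_u\|_{\rm op}\le\eta\ \text{ for all }u,v\big\}$$
has probability $1-o(1)$.

The state is
$$x=(U,B,V,Z,\Theta)\in\mathbb R^R\times\mathbb R^m\times\mathbb R^{m\times m}\times\mathbb R^{D\times m}\times\mathbb R.$$
Let $\mathbf e_u$ be the standard basis of $\mathbb R^R$. The functions $\phi_u(U)=(1-2|U-\mathbf e_u|)_+$ have disjoint supports. Let $\chi$ be the projection onto the ball of radius 2 in $\mathbb R^m$. Writing $\mathrm{sv}_p$ for the $p$th largest singular value, define
$$\mathcal V=\big\{V:\ |V|\le3,\ \ \mathrm{sv}_p(V)\ge1/(50p)\text{ for all }p\le2n\big\},$$
$$\rho_u(V,Z)=\big(|Z|^2-2\langle Z,H_uV\rangle+(1+\eta^2)|V|^2\big)_+^{1/2}+\operatorname{dist}(V,\mathcal V),$$
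$$\psi_j(\rho)=\min\{(\delta_j-\rho)_+,\ \delta_j/2\}.$$
The function $\rho_u$ depends on $H_u$ only through one linear functional. This will keep conditional laws Gaussian.

The two unknown functions are
$$
F(x)=\sum_u\phi_u(U)\sum_{j\in\mathcal J}s_{j,\,u\bmod R_j}\ \psi_j\big(\rho_u(V,Z)\big) \tag{8}
$$
and
$$
\Gamma(x,x')=\begin{cases}\sum_{u,v}\phi_u(U)\phi_v(U')\,(H_u+G_{uv})\chi(B),&\tau=1,\\[2pt]\sum_u\phi_u(U)\,H_u\chi(B),&\tau=0.\end{cases}
$$

Let $W,W'$ be independent $m$-dimensional Wiener processes. Start with $U_0$ uniform on $\{\mathbf e_1,\dots,\mathbf e_R\}$ and all other coordinates zero. The equation is
$$
\begin{aligned}
dU_t&=0,\qquad dB_t=m^{-1/2}dW_t,\qquad dV_t=m^{-1/2}\chi(B_t)\,dW_t'^{\top},\\
dZ_t&=m^{-1/2}\Big(\int\Gamma(X_t,y)\mu_t(dy)\Big)dW_t'^{\top},\qquad d\Theta_t=\int F(y)\mu_t(dy)\,dt.
\end{aligned}\tag{9}
$$
For $\tau=0$, $\Gamma$ does not depend on its second argument, so (9) has both of the forms (S) and (D). For class (O), take $\tau=0$ and replace the last equation by $d\Theta_t=F(X_t)dt$. This does not change $E\Theta_1$.

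**Membership in $\mathcal C$.** On $\mathcal E$, the matrix $Q_u=(1+\eta^2)I-H_u^\top H_u$ satisfies $0\le Q_u\le2\eta^2I$. The first term of $\rho_u$ then equals
$$\big(|Z-H_uV|^2+|Q_u^{1/2}V|^2\big)^{1/2}.$$
Hence $\rho_u$ is Lipschitz with an absolute constant, and
$$
0\le\rho_u(V,Z)-|Z-H_uV|-\operatorname{dist}(V,\mathcal V)\le2\eta|V|. \tag{10}
$$

The derivatives of the $\psi_j$ are nonzero on disjoint intervals. So every sum $\sum_j\pm\psi_j$ is 1-Lipschitz and bounded by 1. Each summand indexed by $u$ or $(u,v)$ in $F$ and $\Gamma$ is thus a product of bounded Lipschitz functions, and at most one summand is nonzero at any point. It follows that $F$ and $\Gamma$ are bounded and Lipschitz with absolute constants.

The linear map $w\mapsto m^{-1/2}zw^\top$ on $\mathbb R^m$ has Hilbert–Schmidt norm $|z|$. Therefore all kernels in (9) are bounded and Lipschitz with absolute constants. Since $|X_0|=1$, every moment of $X$ is bounded independently of $n$. On $\mathcal E$, the equations thus belong to $\mathcal C$ once $\Lambda\ge\Lambda_0(r,\kappa)$.

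### 3.2 Every sign affects the answer

**Lemma 7.** For large $n$ and every $t\in[1/2,1]$, $P(V_t\in\mathcal V)\ge1/2$.

*Proof.* Let $\tilde V=m^{-1/2}\int_0^tB_s\,dW_s'^\top$. By Doob's inequality, $P(\sup_s|B_s|>2)\le1/4$, and outside this event $V_t=\tilde V$. Since $E|\tilde V|^2\le1/2$, we have $P(|\tilde V|>3)\le1/18$.

The Karhunen–Loève expansion on $[0,t]$ is $B_s=\sum_p\lambda_p\varphi_p(s)\alpha_p$. Here the $\varphi_p$ are orthonormal in $L^2[0,t]$, and
$$\lambda_p=\frac{t}{\pi(p-1/2)}\in\Big[\frac1{2\pi p},\frac1p\Big].$$
With $\alpha_p'=m^{-1/2}\int_0^t\varphi_p\,dW'$ we obtain
$$\tilde V=\sum_p\lambda_p\,\alpha_p\alpha_p'^\top,$$
where all the $\alpha_p,\alpha_p'$ are independent $N(0,I/m)$ vectors.

Split the sum at $p_*=10^7n^2$. The tail has second moment at most $1/p_*$, so its norm exceeds $1/(200n)$ with probability at most $0.004$.

The head is $\mathsf A\operatorname{diag}(\lambda_p)\mathsf A'^\top$, where $\mathsf A,\mathsf A'$ are Gaussian $m\times p_*$ matrices. By (G1), all their singular values exceed $1/2$ with probability $1-o(1)$. On these events, for $p\le2n$,
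$$\mathrm{sv}_p(\tilde V)\ge\frac1{8\pi p}-\frac1{200n}\ge\frac1{50p}.$$
The exceptional probabilities sum to less than $1/2$. ∎

Fix the unknown data. On $\{U_0=\mathbf e_u\}$ the solution satisfies $Z_t=(H_u+\tau\bar G_u)V_t$, and $V$ is independent of $U_0$. Consequently
$$
\theta:=E\Theta_1=\sum_{j,i}w_{j,i}\,s_{j,i},\qquad
w_{j,i}=\frac1R\sum_{u\equiv i\ (\mathrm{mod}\ R_j)}\int_0^1E\,\psi_j\big(\rho_u(V_t,(H_u+\tau\bar G_u)V_t)\big)dt .
$$
The weights depend on $(H,G)$ but not on the signs.

On $\mathcal E$, whenever $V_t\in\mathcal V$, (10) shows that the argument of $\psi_j$ is at most $9\eta\le\delta_j/2$. Lemma 7 therefore gives
$$
w_{j,i}\ge\frac{\delta_j}{8R_j}\qquad\text{on }\mathcal E. \tag{11}
$$

### 3.3 Fine scales are expensive to reach

Any evaluation of a coefficient can be simulated by at most one evaluation of $F$ and one of $\Gamma$. Call these evaluations *queries*.

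A query has *label* $u$ if $\phi_u(U)>0$ at its first argument. When $\tau=1$, a $\Gamma$-query also has *second label* $v$ if $\phi_v(U')>0$. Queries lacking a label return zero and can be ignored.

Fix a deterministic algorithm that makes at most $n$ queries, whatever answers it receives. Probabilities now refer to $(H,G,s)$. All $o(1)$ terms are uniform over algorithms.

**Lemma 8.** With probability $1-o(1)$, the following holds for every $F$-query and every $j\in\mathcal J$. If the query has label $u$, and at most $T_j$ earlier $\Gamma$-queries had label $u$, then $\psi_j(\rho_u(V,Z))=0$ at the queried point.

*Proof.* **Step 1: the conditional law.** Condition on the signs. For each $\Gamma$-query, record the vector $(H_u+\tau G_{uv})\chi(B)$. For each $F$-query, record the number $\langle Z,H_uV\rangle$. This record determines all the answers.

Each entry is a linear function of the Gaussian vector $(H,G)$, chosen on the basis of earlier entries. By induction on the queries, the conditional law of $(H,G)$ given the record is Gaussian. Its covariance is the one obtained by treating the chosen linear functions as fixed in advance.

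Consider an $F$-query with label $u$ at $(V,Z)$, and condition on the preceding record. If $|V|>4$, then $\rho_u\ge1$ and there is nothing to prove. Assume $|V|\le4$.

If $\tau=0$, let $P$ be the orthogonal projection onto the span of the vectors $\chi(B)$ in earlier $\Gamma$-queries with label $u$. If $\tau=1$, define $P_v$ in the same way from the queries with labels $(u,v)$. Put
$$\Sigma=I-P\quad(\tau=0),\qquad\qquad\Sigma=\Big(I+\sum_vP_v\Big)^{-1}\quad(\tau=1).$$

First condition only on the linear functions coming from $\Gamma$-queries, treated as fixed. The rows of $H_u$ are then independent with covariance $\Sigma/D$. This is immediate for $\tau=0$. For $\tau=1$, a row $h$ is observed through the vectors $P_v(h+g_v)$, with independent $g_v\sim N(0,I/D)$. Each such observation adds $DP_v$ to the prior precision matrix $DI$.

The corresponding covariance $\mathsf C_0$ of $H_uV$ has trace $|\Sigma^{1/2}V|^2$ and operator norm at most $16/D$. The $F$-queries condition on at most $n$ further scalars. So the true conditional covariance $\mathsf C$ satisfies $0\le\mathsf C\le\mathsf C_0$ and $\operatorname{rank}(\mathsf C_0-\mathsf C)\le n$. Hence
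$$\operatorname{tr}\mathsf C\ge|\Sigma^{1/2}V|^2-16n/D,\qquad\|\mathsf C\|_{\rm op}\le16/D.$$

**Step 2: concentration.** The variable $|Z-H_uV|$ has conditional second moment at least $\operatorname{tr}\mathsf C$. By (G2), its conditional variance is at most $16/D$. Its conditional mean is therefore at least
$$|\Sigma^{1/2}V|-\sqrt{16(n+1)/D}\ge|\Sigma^{1/2}V|-\eta.$$
By Chebyshev's inequality,
$$|Z-H_uV|\ge|\Sigma^{1/2}V|-2\eta$$
except with probability $16/(D\eta^2)=16n^{-8}$. With probability $1-o(1)$, this holds at all the queries under consideration and $\mathcal E$ occurs.

Let $V_*$ be a point of $\mathcal V$ nearest to $V$. Since $\|\Sigma\|_{\rm op}\le1$, (10) gives
$$
\rho_u(V,Z)\ge|\Sigma^{1/2}V|+|V-V_*|-2\eta\ge|\Sigma^{1/2}V_*|-2\eta. \tag{12}
$$

**Step 3: the spectral estimate.** Let $\mathbf f_p$ be the left singular vectors of $V_*$, so that
$$|\Sigma^{1/2}V_*|^2=\sum_p\mathrm{sv}_p(V_*)^2\langle\mathbf f_p,\Sigma\mathbf f_p\rangle.$$
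Suppose that at most $T=T_j$ earlier $\Gamma$-queries had label $u$.

If $\tau=0$, then $\operatorname{rank}P\le T$, so $\sum_{p\le2T}\langle\mathbf f_p,\Sigma\mathbf f_p\rangle\ge T$. The first $2T$ singular values are at least $1/(100T)$. Thus $|\Sigma^{1/2}V_*|^2\ge10^{-4}/T$.

If $\tau=1$, then $\sum_v\operatorname{tr}P_v\le T$, so $\sum_{p\le T}\langle\mathbf f_p,\Sigma^{-1}\mathbf f_p\rangle\le2T$. Use $\langle\mathbf f_p,\Sigma\mathbf f_p\rangle\ge\langle\mathbf f_p,\Sigma^{-1}\mathbf f_p\rangle^{-1}$ and the Cauchy–Schwarz inequality to obtain
$$|\Sigma^{1/2}V_*|^2\ge\frac1{2T}\Big(\sum_{p\le T}\frac1{50p}\Big)^2\ge\frac{(\log T)^2}{5000\,T}.$$

In both cases, (7) and the definition of $T_j$ give
$$|\Sigma^{1/2}V_*|^2\ge10^{-4}J^{2\tau}/T_j\ge10\,\delta_j^2.$$
By (12), $\rho_u\ge3\delta_j-2\eta\ge\delta_j$. Hence $\psi_j(\rho_u)=0$. ∎

### 3.4 Many signs remain unseen

**Proposition 9.** There is an absolute constant $c_1>0$ such that, for large $n$, the output $\hat\theta$ of any deterministic algorithm with at most $n$ queries satisfies
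$$P\Big(\mathcal E\text{ occurs and }|\hat\theta-\theta|\ge c_1n^{-1/2}(\log n)^{1+\tau}\Big)\ge0.09.$$

*Proof.* Run the algorithm also against a modified oracle. At an $F$-query with label $u$, this oracle keeps in (8) only the levels $j$ for which more than $T_j$ earlier $\Gamma$-queries had label $u$. Say that the signs in the retained terms are *opened*.

On the event of Lemma 8, the two runs coincide, by induction on the queries. Up to probability $o(1)$, it therefore suffices to study the modified run.

Condition on $(H,G)\in\mathcal E$ and on the indices and values of the opened signs. The output is then fixed. The unopened signs remain independent and uniform, because the modified run has never read them.

Let $n_u$ be the total number of $\Gamma$-queries with label $u$. Let $O_j$ be the number of opened signs of level $j$. Then $O_j\le\#\{u:n_u>T_j\}$. The geometric growth of $T_j$ gives
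$$\sum_jO_jT_j\le\sum_u\ \sum_{j:\,T_j<n_u}T_j\le2\sum_un_u\le2n.$$
If $O_j>R_j/2$, then $O_jT_j>4n/J$. So at least $J/2$ levels have $O_j\le R_j/2$.

Let $S$ be the sum of $w_{j,i}s_{j,i}$ over the unopened signs, and let $\mathsf v$ be its conditional variance. By (11), each of those levels contributes to $\mathsf v$ at least
$$\frac{R_j}2\Big(\frac{\delta_j}{8R_j}\Big)^2\ge\frac{\delta_j^2JT_j}{2048\,n}\ge\frac{c'J^{1+2\tau}}n,$$
with $c'>0$ absolute. Hence $\mathsf v\ge c'J^{2+2\tau}/(2n)$.

A weighted sum of independent signs satisfies $ES^4\le3\mathsf v^2$. The Paley–Zygmund inequality gives $P(|S|\ge\sqrt{\mathsf v}/2)\ge3/16$. By symmetry, $P(|S-a|\ge\sqrt{\mathsf v}/2)\ge3/32$ for every constant $a$.

Under our conditioning, $\theta-\hat\theta$ has the form $S-a$. Since $3/32>0.09$ and $P(\mathcal E)=1-o(1)$, the proposition follows. ∎

### 3.5 Proof of Theorem 2

Let
$$n=\big\lfloor c_2\,\varepsilon^{-2}\log^{2+2\tau}(1/\varepsilon)\big\rfloor,\qquad c_2=(c_1/6)^2.$$
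For small $\varepsilon$ we have $\log n\ge\log(1/\varepsilon)$, so the error threshold in Proposition 9 is at least $6\varepsilon$.

An algorithm for (E) with $f(x)=\Theta$ estimates $\theta$ with root-mean-square error at most $\varepsilon$. So does an algorithm for (P) applied to (9), because $\Theta_1=\theta$ is deterministic there. In that case the given noise counts as internal randomness of the algorithm.

Suppose such an algorithm makes at most $n/50$ queries in expectation on every instance in $\mathcal E$. Stop it after $n$ queries. On each such instance, the probability that it is stopped early or errs by more than $5\varepsilon$ is at most $1/50+1/25=0.06$.

Average over the instances and fix a suitable value of the internal randomness. This gives a deterministic algorithm with at most $n$ queries and
$$P(\mathcal E,\ |\hat\theta-\theta|>5\varepsilon)\le0.06,$$
which contradicts Proposition 9.

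Each coefficient evaluation uses at most two queries, so some instance requires at least $n/100$ evaluations in expectation. The dimension of the instances is $O(n^{13})$. ∎

## 4. Complements

**The drift-only bound is sharp even without noise.** In Section 3 take $m=1$ and $\mathcal V=[1/2,1]$. Delete $B$ and replace $\chi(B)$ by $1$. Use the kernel $\Gamma$ of the case $\tau=1$ together with the thresholds $T_j$ of the case $\tau=0$. Let
$$dV_t=dt,\qquad dZ_t=\int\Gamma(X_t,y)\mu_t(dy)\,dt.$$
Lemma 7 is now trivial. Step 3 of Lemma 8 becomes $|\Sigma^{1/2}V_*|^2\ge1/(4(1+T))\ge10^{-4}/T$. The rest of the proof is unchanged. Thus noiseless Vlasov equations with Lipschitz kernels already have complexity $\Theta(\varepsilon^{-2}\log^2(1/\varepsilon))$.

**Some structure in the measure dependence is necessary.** The paper [1] allows arbitrary $\mathcal W_2$-Lipschitz dependence on the law. Suppose such coefficients are evaluated at finitely supported measures, at a cost equal to the number of atoms.

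Let $\lambda$ be uniform on $R\ge e^{cd}$ unit vectors of $\mathbb R^d$ with mutual distances at least 1. A measure with at most $R/2$ atoms is at $\mathcal W_2$-distance at least $8^{-1/2}>1/3$ from $\lambda$, since half of the mass of $\lambda$ must move by at least $1/2$. Consider the two equations
$$dU_t=0,\quad U_0\sim\lambda,\qquad d\Theta_t=\pm\big(\tfrac13-\mathcal W_2(\operatorname{Law}U_t,\lambda)\big)_+dt,\quad\Theta_0=0.$$
Their coefficients agree at all such measures, but $\Theta_1=\pm1/3$. Accuracy $1/10$ therefore has cost exponential in $d$.

**Scope.** The lower bounds are worst-case over the dimension and use random initial values. They do not rule out faster methods in a fixed dimension or for smoother coefficients. For infinite Lévy measures, Theorem 1 uses the unit-cost convention of Section 1.2 for jump increments.
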